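\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\partial}
\newcommand{\calo}{\mathcal{O}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Der}{Der}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{Qu}{Question}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Proposition B}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title[Normal crossings and radical Jacobian ideals]{Recognizing normal crossings from the Jacobian ideal: an elementary proof}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification: 32S25, 32A27. \\
{\it Keywords}: normal crossings, free divisor, radical Jacobian ideal, logarithmic vector field, tangent cone}

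\begin{document}

\begin{abstract}
E.~Faber characterized normal crossing divisors by three properties: they are free, their Jacobian ideal is radical, and their normalization is smooth. We give a short proof of this theorem that needs only textbook facts. The proof makes no use of the third property, so it also confirms Faber's conjecture that the first two suffice. As a by-product, a free divisor with normal crossings in codimension 1 has normal crossings everywhere.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $D$ be a reduced hypersurface in an $n$-dimensional complex manifold $S$, with equation $h=0$ near a point $p$. One says that $D$ has \emph{normal crossings} at $p$ if suitable coordinates turn $h$ into $x_1\cdots x_m$. How can this be read off from $h$ when neither the coordinates nor the irreducible factors of $h$ are known? \\

Faber \cite[Thm.~A]{Fab15} answered this question with K.~Saito's notion of a free divisor \cite{Sai80}: it is necessary and sufficient that $D$ be free, that the partial derivatives of $h$ generate a radical ideal, and that the normalization of $D$ be smooth. Her proof passes to the irreducible components by the theory of splayed divisors \cite{Fab13}. It then applies a formula of Piene \cite{Pie79}, which links the Jacobian ideal, the conductor and the ramification ideal of a smooth normalization.

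The other proof known to us is that of Granger and Schulze \cite[Thm.~1.8]{GS14}, who also allow several variants of the hypothesis. It too rests on Piene's formula. In addition it uses the Mather--Yau Theorem, a duality for logarithmic residues, and Saito's description of the divisors whose logarithmic 1-forms are generated by closed forms.

Faber conjectured that the assumption on the normalization is redundant \cite[Conj.~1]{Fab15}. Liao and Schulze \cite{LS} proved this for quasihomogeneous divisors by means of Lie algebra representations, and Epure and Schulze \cite{ES} treated monomial Jacobian ideals. We are not aware of an earlier proof of the general case. \\

Our aim is a direct proof of Faber's theorem, independent of all these results. It yields the conjecture at no extra cost:

\begin{thma}[Thm.~\ref{Thm:main}]
Normal crossing divisors are exactly the free divisors with radical Jacobian ideal. In particular, a free divisor with radical Jacobian ideal has a smooth normalization.
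\end{thma}

The idea is to recover the vector fields $x_1\D_{x_1},\ldots,x_m\D_{x_m}$, to first order, before the coordinates are known. At a smooth point of $D$, the members of a basis $\delta_1,\ldots,\delta_n$ of logarithmic vector fields satisfy a linear relation $\sum r_i\delta_i=0$. When the Jacobian ideal is radical, the suitably scaled coefficients $r_i$ are eigenvalues of holomorphic matrices. So they are bounded, and along each irreducible component of $D$ they have limits $a_i$ at $p$. The field $\sum a_i\delta_i$ is the one we want. Its linear part forces the component to be smooth and transversal to the others.

There is no induction and no reduction to special cases. Beyond the basics of local analytic geometry we use the Auslander--Buchsbaum formula (only to translate the definition of freeness), the Nullstellensatz, Riemann's extension theorem and Hurwitz's Theorem. \\

The $r_i$ turn out to be logarithmic residues. Hence the same argument removes the normalization from \cite[Prop.~C]{Fab15} and answers \cite[Question~5]{Fab15}:

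\begin{thmb}[Prop.~\ref{Prop:residue}]
A free divisor has normal crossings as soon as it has normal crossings in codimension 1, or as soon as the residues of its logarithmic 1-forms are weakly holomorphic.
\end{thmb}

Section \ref{Sec:main} fixes the notation and contains the whole proof of Theorem A. The origins of its ingredients are recorded in Remark \ref{Rem:credit}. In section \ref{Sec:residue} we make the connection with residues and deduce Proposition B.

\section{Free divisors with radical Jacobian ideal} \label{Sec:main}

All statements are local, so we take $(S,p)=(\C^n,0)$ and write $\calo=\C\{x_1,\ldots,x_n\}$ and $\D_j=\D_{x_j}$. Let $D=\{h=0\}$ pass through $0$, where $h=h_1\cdots h_m$ is reduced with irreducible factors $h_\alpha$, and put $D_\alpha=\{h_\alpha=0\}$. The \emph{Jacobian ideal} is $J_h=(\D_1h,\ldots,\D_nh)\subseteq\calo$. The singular locus $\Sing D$ has the local ring
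\[ \calo_{\Sing D}=\calo/((h)+J_h). \]
Germs are represented on a neighbourhood of $0$, which we shrink when necessary. As $h$ is reduced, $\dim\Sing D\le n-2$. Thus $D^\circ=D\setminus\Sing D$ is dense in $D$, and $D_\alpha^\circ=D_\alpha\setminus \Sing D$ is dense in $D_\alpha$.

For a vector field $\delta$ we denote by $\delta f$ the derivative of a function $f$, by $\delta(y)\in\C^n$ the value at a point $y$, and by $d_y\delta$ the Jacobian matrix at $y$. The field is \emph{logarithmic} if $\delta h\in(h)$. By the Leibniz rule and unique factorization, this is equivalent to $\delta h_\alpha\in(h_\alpha)$ for all $\alpha$. The logarithmic fields form an $\calo$-module $\Der(\log D)$.

\begin{definition}
The divisor $D$ is \emph{free} at $0$ if $\calo_{\Sing D}$ is zero or Cohen--Macaulay of dimension $n-2$.
\end{definition}

\begin{remark} \label{Rem:free}
This is the definition used in \cite{Fab15}. It is equivalent to Saito's, namely that $\Der(\log D)$ is free of rank $n$, see \cite{Ale90}. We recall the reason. Logarithmic fields are the same as relations among $\D_1h,\ldots,\D_nh,h$, which gives an exact sequence
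\[ 0\to\Der(\log D)\to\calo^{n+1}\to\calo\to\calo_{\Sing D}\to0. \]
By the Auslander--Buchsbaum formula, the first module is free if and only if the last one is zero or has depth at least $n-2$. Now use $\dim\calo_{\Sing D}\le n-2$.
\end{remark}

The equivalence of (1) and (2) below is Faber's theorem.

\begin{theorem} \label{Thm:main}
For a divisor $D=\{h=0\}$ as above the following are equivalent: \\
(1) $D$ has normal crossings at $0$. \\
(2) $D$ is free at $0$, $J_h$ is radical, and the normalization of $(D,0)$ is smooth. \\
(3) $D$ is free at $0$ and $J_h$ is radical. \\
(4) $D$ is free at $0$ and $(h)+J_h$ is radical.
\end{theorem}

Only $(4)\Rightarrow(1)$ requires work. It is done in three steps: \\
(i) We write down the relation that a basis of $\Der(\log D)$ satisfies on $D^\circ$, and show that its coefficients are bounded (Lemmas \ref{Lem:relation} and \ref{Lem:bounded}). \\
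(ii) Boundedness implies that each $D_\alpha$ is smooth (Lemma \ref{Lem:smooth}). \\
(iii) It also implies that the $h_\alpha$ are part of a coordinate system (Prop.~\ref{Prop:bounded}).

\subsection{The relation among logarithmic vector fields} \label{Sub:relation}

Suppose that $D$ is free at $0$, and fix a basis $\delta_1,\ldots,\delta_n$ of $\Der(\log D)$. The fields $h\D_j$ are logarithmic, so we can define $b_{ij},c_{i\beta}\in\calo$ by
\begin{equation} \label{Equ:bc}
h\D_j=\sum_{i=1}^n b_{ij}\delta_i, \qquad \delta_ih_\beta=c_{i\beta}h_\beta .
\end{equation}
The field $(\D_kh)\D_j-(\D_jh)\D_k$ annihilates $h$, so it is an $\calo$-linear combination of the $\delta_i$. Multiplying it by $h$ and comparing the coefficients of $\delta_i$, we find
\begin{equation} \label{Equ:koszul}
b_{ij}\,\D_kh-b_{ik}\,\D_jh\in(h) \qquad\text{for all } i,j,k.
\end{equation}
On $D^\circ$ the vector $(b_{i1},\ldots,b_{in})$ is therefore proportional to the gradient of $h$, which does not vanish there. This defines holomorphic functions $r_1,\ldots,r_n$ on $D^\circ$ with
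\begin{equation} \label{Equ:r}
b_{ij}=r_i\,\D_jh \quad\text{on } D^\circ, \qquad j=1,\ldots,n.
\end{equation}

\begin{lemma} \label{Lem:relation}
At every point $y\in D_\alpha^\circ$ one has
\[ \sum_i r_i(y)\delta_i(y)=0 \qquad\text{and}\qquad
\sum_i r_i(y)c_{i\beta}(y)=\begin{cases}1&\text{if }\beta=\alpha,\\ 0&\text{if }\beta\ne\alpha.\end{cases} \]
\end{lemma}

\begin{proof}
Evaluating the first equation of \eqref{Equ:bc} at $y$ gives $\sum_i b_{ij}(y)\delta_i(y)=0$. Applying it to $h_\beta$ gives
\[ \sum_i b_{ij}c_{i\beta}=(h/h_\beta)\,\D_jh_\beta . \]
On $D_\alpha$ the right side equals $\D_jh$ if $\beta=\alpha$, and $0$ otherwise. Choose $j$ with $\D_jh(y)\neq0$ and divide both identities by this number.
\end{proof}

\begin{example} \label{Ex:nc}
(1) For $h=x_1\cdots x_m$, a basis of $\Der(\log D)$ is given by $x_1\D_1,\ldots,x_m\D_m$, $\D_{m+1},\ldots,\D_n$. On $D^\circ_\alpha$ we have $r_\alpha=1$, and the other $r_i$ vanish. \\
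(2) For the cusp $h=x_1^3-x_2^2$, take $\delta_1=2x_1\D_1+3x_2\D_2$ and $\delta_2=2x_2\D_1+3x_1^2\D_2$. At the point $(t^2,t^3)$ we get $r_1=1/6$ and $r_2=-1/(6t)$. Here $r_2$ is unbounded, and $J_h=(x_1^2,x_2)$ is not radical.
\end{example}

\begin{lemma} \label{Lem:bounded}
If $(h)+J_h$ is radical, then the $r_i$ are bounded near $0$.
\end{lemma}

\begin{proof}
We claim that every $b_{ij}$ vanishes on $\Sing D$. Suppose that $b_{ij}(z)\ne0$ for some $z\in\Sing D$. The $n-1$ fields $b_{ij}\D_k-b_{ik}\D_j$, $k\ne j$, are then linearly independent at $z$. By \eqref{Equ:koszul}, $h$ satisfies a homogeneous linear differential equation along each of their trajectories. So their local flows preserve $D$ and, being biholomorphic, also $\Sing D$. Applying these flows to $z$ one after the other gives an immersion $(\C^{n-1},0)\to(\C^n,z)$ with image in $\Sing D$. This contradicts $\dim\Sing D\le n-2$ and proves the claim.

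By the Nullstellensatz and the hypothesis, $b_{ij}\equiv\sum_k g_{ijk}\D_kh$ modulo $h$ for some $g_{ijk}\in\calo$. For $y\in D^\circ$, equation \eqref{Equ:r} becomes
\[ \sum_k g_{ijk}(y)\,\D_kh(y)=r_i(y)\,\D_jh(y), \qquad j=1,\ldots,n. \]
Thus $r_i(y)$ is an eigenvalue of the matrix $(g_{ijk}(y))_{j,k}$, whose entries are bounded near $0$.
\end{proof}

\subsection{Smoothness and transversality of the components} \label{Sub:components}

We keep the notation of section \ref{Sub:relation} and assume now that the $r_i$ are bounded near $0$.

Fix $\alpha$. Since the germ $(D_\alpha,0)$ is irreducible, a bounded holomorphic function on $D_\alpha^\circ$ has a limit at $0$. Indeed, by Riemann's extension theorem it extends holomorphically to the normalization of $D_\alpha$, and the normalization map is finite with a single point over $0$ (see \cite[Section 4.4]{dJP}). So we may define
\[ a_i=\lim_{D_\alpha^\circ\ni y\to0}r_i(y)\in\C, \qquad \xi_\alpha=\sum_i a_i\delta_i . \]
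Letting $y\to0$ in Lemma \ref{Lem:relation}, we obtain
\begin{equation} \label{Equ:xi}
\xi_\alpha(0)=0, \qquad \xi_\alpha h_\beta=u_{\alpha\beta}h_\beta \quad\text{with}\quad
u_{\alpha\beta}(0)=\begin{cases}1&\text{if }\beta=\alpha,\\ 0&\text{if }\beta\ne\alpha,\end{cases}
\end{equation}
where $u_{\alpha\beta}=\sum_i a_ic_{i\beta}$. Let $L_\alpha=d_0\xi_\alpha$ be the linear part of $\xi_\alpha$.

\begin{lemma} \label{Lem:smooth}
The component $D_\alpha$ is smooth at $0$.
\end{lemma}

\begin{proof}
Write $f,\xi,L$ for $h_\alpha,\xi_\alpha,L_\alpha$. Choose points $y_\nu\to0$ in $D_\alpha^\circ$ such that the unit covectors $d_{y_\nu}f/|d_{y_\nu}f|$ converge, and call the limit $\ell$. This is a non-zero linear form on $\C^n$. We show first that
\begin{equation} \label{Equ:ell}
\ell(\delta_i(0))=0 \ \text{ for all } i, \qquad\text{and}\qquad \ell\circ L=\ell .
\end{equation}
Let $y\in D_\alpha^\circ$. Then $d_yf(\delta_i(y))=c_{i\alpha}(y)f(y)=0$, and the first assertion follows in the limit. For the second, consider the field $\eta=\sum_i r_i(y)\delta_i$, in which $y$ is fixed and the coefficients are constants. By Lemma \ref{Lem:relation} we have $\eta(y)=0$, and $\eta f=uf$ with $u(y)=1$. Differentiating the last equation at $y$ gives
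\[ d_yf\circ d_y\eta=d_yf . \]
As $y\to0$, the matrix $d_y\eta=\sum_i r_i(y)\,d_y\delta_i$ tends to $L$. Dividing by $|d_yf|$ and letting $y$ run through the $y_\nu$ completes the proof of \eqref{Equ:ell}.

Next we compute $\ell(\xi(y))$ for $y\in D^\circ_\alpha$ in two ways. Since $\xi(0)=0$ and $\ell\circ L=\ell$, it equals $\ell(y)+O(|y|^2)$. By Lemma \ref{Lem:relation} it also equals
\[ \sum_i\bigl(a_i-r_i(y)\bigr)\,\ell(\delta_i(y)). \]
In each term the first factor tends to $0$, and the second is $O(|y|)$ by \eqref{Equ:ell}. Hence
\begin{equation} \label{Equ:tangent}
\ell(y)=o(|y|) \qquad\text{as } y\to0 \text{ in } D_\alpha ,
\end{equation}
at first on $D_\alpha^\circ$ and then on $D_\alpha$ by density.

Let $F$ be the initial form of $f$, of degree $k\geq 1$. The estimate \eqref{Equ:tangent} implies that the tangent cone $\{F=0\}$ lies in $\{\ell=0\}$. To check this, let $\ell(v)\neq0$, and let $B$ be an open ball around $v$ whose closure misses $\{\ell=0\}$. By \eqref{Equ:tangent}, $tB$ misses $D_\alpha$ for small $t>0$. So the functions $t^{-k}f(tx)$ have no zeros in $B$. They converge uniformly on $B$ to $F\not\equiv0$ as $t\to 0$, and Hurwitz's Theorem gives $F(v)\ne0$.

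It follows that $F$ is a non-zero constant multiple of $\ell^k$. Now compare the terms of degree $k$ in $\xi f=u_{\alpha\alpha}f$. On the left we get $d_xF(Lx)=kF(x)$, because $\ell\circ L=\ell$. On the right we get $F(x)$. Thus $k=1$.
\end{proof}

\begin{proposition} \label{Prop:bounded}
If $D$ is free at $0$ and the $r_i$ are bounded near $0$, then $D$ has normal crossings at $0$.
\end{proposition}

\begin{proof}
By Lemma \ref{Lem:smooth} the linear forms $\ell_\beta=d_0h_\beta$ are non-zero. The linear terms of \eqref{Equ:xi} say that $\ell_\alpha\circ L_\alpha=\ell_\alpha$ and $\ell_\beta\circ L_\alpha=0$ for $\beta\ne\alpha$. Composing a relation $\sum_\beta\lambda_\beta\ell_\beta=0$ with $L_\alpha$ therefore gives $\lambda_\alpha=0$. So $\ell_1,\ldots,\ell_m$ are linearly independent, and $h_1,\ldots,h_m$ are part of a coordinate system at $0$.
\end{proof}

\subsection{Conclusion of the proof}

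\begin{proof}[Proof of Theorem \ref{Thm:main}]
$(1)\Rightarrow(2)$: In suitable coordinates $h$ is a unit times $x_1\cdots x_m$, and the unit can be absorbed into $x_1$. The ideal $J_h$ does not depend on the coordinates. It is generated by the squarefree monomials $h/x_1,\ldots,h/x_m$, so it is radical. Freeness follows from Example \ref{Ex:nc}\,(1) and Remark \ref{Rem:free}. The normalization is the disjoint union of the hyperplanes $\{x_\alpha=0\}$.

$(2)\Rightarrow(3)$ is trivial.

$(3)\Rightarrow(4)$: The function $h$ is constant on each irreducible component of the germ $\{dh=0\}$ at $0$, and hence vanishes there. By the Nullstellensatz $h\in\sqrt{J_h}=J_h$, so $(h)+J_h=J_h$.

$(4)\Rightarrow(1)$: Combine Lemma \ref{Lem:bounded} and Proposition \ref{Prop:bounded}.
\end{proof}

\begin{remark} \label{Rem:credit}
Section \ref{Sub:relation} is a direct route to facts that were known. The conclusion of Lemma \ref{Lem:bounded} also follows from \cite[Thm.~1.6]{GS14} and \cite[(2.13)]{Sai80}, once the $r_i$ are identified as residues. Up to a unit and signs, the $b_{ij}$ are the submaximal minors of the coefficient matrix of the $\delta_i$, and these were compared with the Jacobian ideal in \cite[Prop.~5]{LS}. Integrating logarithmic fields goes back to \cite[\S3]{Sai80}. The eigenvalue argument is the usual determinant trick for endomorphisms of an ideal, as in the Grauert--Remmert normality criterion. Linear parts of logarithmic fields were studied in \cite{GS06}, and in \cite{LS} their action on the variables of lowest weight is used to find a smooth component. What we believe to be new is section \ref{Sub:components}: the fields $\xi_\alpha$ and the tangent cone argument.
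\end{remark}

\section{Normal crossings in codimension 1 and the logarithmic residue} \label{Sec:residue}

We recall some notions from \cite[\S\S1--2]{Sai80}. A meromorphic 1-form $\omega$ is \emph{logarithmic} along $D$ if $h\omega$ and $dh\wedge\omega$ are holomorphic. Near a point of $D^\circ$ it can be written as $\omega=g\,dh/h+\theta$ with $g$ and $\theta$ holomorphic. The restrictions $g|_{D^\circ}$ glue to a function $\rho(\omega)$ on $D^\circ$, the \emph{residue} of $\omega$. It is \emph{weakly holomorphic} at $0$ if it is bounded near $0$, or equivalently, if it is holomorphic on the normalization of $(D,0)$. Finally, $D$ has \emph{normal crossings in codimension 1} if it has normal crossings outside an analytic subset of dimension at most $n-3$.

\begin{proposition} \label{Prop:residue}
If $D$ is free at $0$, the following are equivalent: \\
(i) $D$ has normal crossings at $0$. \\
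(ii) Near $0$, $D$ has normal crossings in codimension 1. \\
(iii) Every germ at $0$ of a logarithmic 1-form has a weakly holomorphic residue.
\end{proposition}

\begin{proof}
The implication (i) $\Rightarrow$ (ii) is clear, and (ii) $\Rightarrow$ (iii) holds for every divisor by \cite[(2.13)]{Sai80}. Assume (iii). With the notation of \eqref{Equ:bc}, put
\[ \omega_i=\frac1h\sum_k b_{ik}\,dx_k . \]
By \eqref{Equ:koszul}, the forms $dh\wedge\omega_i$ and $(\D_jh)\,\omega_i-b_{ij}\,dh/h$ are holomorphic. So $\omega_i$ is logarithmic, and $\rho(\omega_i)=r_i$ by \eqref{Equ:r}. Hence the $r_i$ are bounded near $0$, and Proposition \ref{Prop:bounded} gives (i).
\end{proof}

\begin{example}
Freeness cannot be omitted from either result. The cone $x_1x_2=x_3^2$ in $\C^3$ has a radical Jacobian ideal. The Whitney umbrella $x_1^2=x_2^2x_3$ satisfies (ii), and hence (iii). Both germs are irreducible and singular, so neither has normal crossings at $0$.
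\end{example}

Faber also conjectured that, for radical $J_h$, freeness follows from a condition on dimensions alone \cite[Conj.~2]{Fab15}. Our argument needs a basis of $\Der(\log D)$ from the start and does not decide this. In view of Theorem \ref{Thm:main}, her conjecture amounts to a positive answer to the following

\begin{Qu}[Faber]
If $J_h$ is radical and all its minimal primes have height 2, must $D$ have normal crossings?
\end{Qu}

\end{document}
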